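\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\kbar}{\bar{\mathfrak{k}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
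\DeclareMathOperator{\vol}{vol}

\title[Abscissae of representation zeta functions]{Abscissae of convergence of representation zeta functions of semisimple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the representation zeta function of a compact open subgroup of a semisimple $p$-adic group has abscissa of convergence at most $1$. This bound is optimal; the best previous one was $2$. For a compact DVR $\fo$ of characteristic $0$ we show that the abscissa of $\SL_n(\fo)$ equals $2/n$ if and only if $n\leq 7$, and that it lies in $[1/4,1/2)$ for all $n\geq 5$. The abscissa of $\Sp_4(\fo)$ is $1/2$. We impose no condition on the residue characteristic or on the rank-loci of the commutator matrix.
\end{abstract}

\maketitle

\section{Introduction}

For a profinite group $G$ let $r_i(G)$ count the continuous irreducible complex representations of degree $i$ up to isomorphism. When these numbers are finite one forms the \emph{representation zeta function}
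\[
\zeta_G(s)=\sum_{i\geq 1} r_i(G)\,i^{-s}.
\]
Its \emph{abscissa of convergence} $\alpha(G)$ measures the growth of the $r_i(G)$: for infinite $G$ it is the upper limit of $\log\big(\sum_{i\leq m}r_i(G)\big)/\log m$ as $m\to\infty$.

\subsection{Main results}
Throughout, $\fo$ is a compact discrete valuation ring of characteristic $0$ with uniformizer $\pi$, field of fractions $\fk$, and residue field of cardinality $q$ and characteristic $p$. We let $\bG$ be a non-trivial connected semisimple $\fk$-group with Lie algebra $\fg$, and $G$ a compact open subgroup of $\bG(\fk)$. Commensurable groups have the same abscissa \cite[Corollary~4.5]{LL}, so $\alpha(G)$ depends only on $\fg$.

Zordan \cite{Zo} gives a formula for the abscissa under the hypothesis that the commutator matrix of the associated Lie lattice has geometrically smooth rank-loci. He checks this hypothesis for $\mathfrak{sl}_4(\fo)$ with $p$ odd, where his computation yields $\alpha(\SL_4(\fo))=1/2$. The results below need no such hypothesis.

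\subsubsection{Semisimple groups}
The first result applies to every Lie type.

\begin{main}\label{main:all}
Assume that $\fg$ is simple over $\fk$, and let $h$ be the common Coxeter number of the simple factors of $\fg\otimes\kbar$. Then
\[
\frac2h\leq\alpha(G)\leq\max\Big\{\frac2h,\ \frac{h-2}{h+2}\Big\}.
\]
\end{main}

The lower bound is due to Larsen and Lubotzky \cite[Proposition~6.6]{LL}. The abscissa of a direct product is the largest abscissa of a factor, so we obtain the optimal universal bound.

\begin{maincor}\label{main:one}
For every semisimple $\bG$ we have $\alpha(G)\leq1$, with equality if and only if $\fg\otimes\kbar$ has a factor of type $A_1$. If $\bG$ is absolutely simple of type $B_2=C_2$, then $\alpha(G)=1/2$.
\end{maincor}

\subsubsection{Special linear groups and their forms}
In type $A$ we prove more.

\begin{main}\label{main:typeA}
Assume that $\fg\otimes\kbar\cong\mathfrak{sl}_n(\kbar)$.
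\begin{enumerate}
\item If $n\geq5$, then $\alpha(G)\leq 2(\lfloor n^2/4\rfloor-1)/n^2<1/2$.
\item If $2\leq n\leq7$, then $\alpha(G)=2/n$.
\end{enumerate}
\end{main}

\subsubsection{Lower bounds for split groups}
The range of $n$ in the second part cannot be enlarged. This is a consequence of the next result.

\begin{main}\label{main:lower}
Assume that $\fg$ is split and simple, with positive roots $\Phi^+$ and highest root $\theta$. For every non-zero dominant coweight $\lambda$,
\[
\alpha(G)\geq\frac{\sum_{\beta\in\Phi^+}\beta(\lambda)}{\theta(\lambda)\,\dim\fg}.
\]
\end{main}

For $\mathfrak{sl}_n$ and the fundamental coweight of index $\lfloor n/2\rfloor$, the numerator is $\lfloor n^2/4\rfloor$ and $\theta(\lambda)=1$. The resulting bound is at least $1/4$, and for $n=8$ it is $16/63$. It therefore exceeds $2/n$ for all $n\geq8$.

\begin{maincor}\label{main:SLn}
Let $n\geq2$. Then $\alpha(\SL_n(\fo))=2/n$ if and only if $n\leq7$. For all $n\geq5$,
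\[
\frac14\leq\frac{\lfloor n^2/4\rfloor}{n^2-1}\leq\alpha(\SL_n(\fo))\leq\frac{2(\lfloor n^2/4\rfloor-1)}{n^2}<\frac12 .
\]
\end{maincor}

\begin{rem}
We do not determine $\alpha(\SL_n(\fo))$ for $n\geq8$, where our two bounds differ by a factor less than $2$. We expect the lower bound $\lfloor n^2/4\rfloor/(n^2-1)$ to be the true value, but we have not proved this.
\end{rem}

\subsection{Background and motivation}
The groups $G$ provide the non-archimedean Euler factors of the representation zeta functions of arithmetic groups with the congruence subgroup property \cite[Proposition~1.3]{LL}. Few of their abscissae were known. Jaikin-Zapirain \cite{Ja} found the value $1$ for $\SL_2(\fo)$, and Avni, Klopsch, Onn and Voll \cite{AKOV} found $2/3$ in type $A_2$. Larsen and Lubotzky found $2/n$ for the norm-one group of a division algebra of degree $n$ \cite[Theorem~7.1]{LL}. Together with \cite{Zo} and the base change results of \cite[Theorem~B]{AKOV}, these works account for Theorem~\ref{main:typeA}(2) when $n\leq4$ or $\bG$ is anisotropic. To our knowledge the other cases, and type $B_2$, are new. The groups $\SL_5$ and $\mathrm{SU}_5$ are proposed for future study in \cite{Zo}.

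Upper bounds independent of the rank were first proved by Aizenbud and Avni \cite{AA}, who related them to rational singularities of representation varieties of surface groups. Along the same route Budur \cite{Bu} proved $\alpha(G)<2$ for $\SL_n$, and Herbig, Schwarz and Seaton \cite{HSS} proved $\alpha(G)<2$ for all semisimple groups. A surface of genus $g$ detects convergence at $s=2g-2$, so these results already use the smallest available genus.

In the other direction, $\alpha(G)\geq1/15$ for isotropic $\bG$ by \cite[Theorem~8.1]{LL}, which is proved by constructing many conjugacy classes in finite quotients of $G$. Thus the formula $2/n$ was known to fail for $\SL_n(\fo)$ when $n$ is large. Corollary~\ref{main:SLn} says exactly when it fails.

\subsection{Techniques and main technical result}

\subsubsection{Poincar\'e series and boundary divisors}
For $x\in\fg$ let $\omega_x$ be the alternating form $(y,z)\mapsto\langle x,[y,z]\rangle$, where $\langle\ ,\ \rangle$ is the Killing form. Put
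\[
\exp\omega_x=\sum_{j\geq0}\omega_x^{\wedge j}/j!\in{\textstyle\bigwedge}\fg^*.
\]
Its coordinates are the principal Pfaffians of the commutator matrix, and its coordinate of degree $0$ is $1$.

\begin{defn}
An \emph{adapted compactification} of $\fg$ is a smooth projective $\fk$-variety $X$, containing $\fg$ as a dense open subset, such that
\begin{enumerate}
\item $X\smallsetminus\fg$ is a divisor with simple normal crossings;
\item the action of $\fg$ on itself by translations extends to $X$;
\item $x\mapsto[\exp\omega_x]$ extends to a morphism $X\to\mathbb{P}(\bigwedge\fg^*)$, and the coordinate of degree $0$ vanishes precisely on $X\smallsetminus\fg$.
\end{enumerate}
For an irreducible component $E$ of $X\smallsetminus\fg$ over $\kbar$, let $A_E+1$ be the order of the pole of the volume form $dx$ along $E$. Let $f_E>0$ be twice the largest order of a pole along $E$ of a coordinate of $\exp\omega_x$.
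\end{defn}

\begin{main}\label{main:div}
Adapted compactifications exist, and for each of them
\[
\alpha(G)\leq 2\max_E\,(A_E/f_E-1).
\]
\end{main}

This is a variant of the description of candidate poles by a resolution of singularities in \cite{AKOV}. The setting of equivariant compactifications of vector groups is that of Chambert-Loir and Tschinkel \cite{CT}.

\subsubsection{Logarithmic derivations}
The main point of the paper is that $A_E/f_E$ can be bounded without knowing $X$. Translations preserve $E$, so constant vector fields do not increase the order of the pole along $E$ of any algebraic function on $\fg$. We apply this to the eigenvalues and spectral projections of the generic element of $\fg$. The problem then becomes one about lattices over a discrete valuation ring whose residue field has characteristic $0$.

Three of our estimates have known counterparts. Inequality \eqref{eq:springer} is an infinitesimal version of the Kazhdan--Lusztig formula for the dimension of an affine Springer fibre \cite{KL}. The exponent in Lemma~\ref{lem:birkhoff} is the one in Birkhoff's count of subgroups \cite{Bi}. Lemma~\ref{lem:gap} is analogous to the fact that a random perturbation makes the eigenvalues of a complex matrix well conditioned \cite{BKMS}. None of these results is used in the proofs.

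\subsection{Organization of the paper}
Part~\ref{part:one} proves Theorems~\ref{main:div} and~\ref{main:all}. Part~\ref{part:two} refines the estimates in type $A$ and proves Theorem~\ref{main:typeA}. Part~\ref{part:three} proves Theorem~\ref{main:lower}; it depends only on Section~\ref{sec:integral}.

\subsection{Notation}
An algebraic closure of $\fk$ is denoted by $\kbar$. If $M$ and $M'$ are full lattices in the same vector space over a discretely valued field, we put
\[
[M:M']=\operatorname{length}(M/M\cap M')-\operatorname{length}(M'/M\cap M').
\]
This quantity is additive in chains of lattices and in short exact sequences. The usual index of a subgroup is written $|M:M'|$.

\part{Semisimple groups}\label{part:one}

\section{Reduction to boundary divisors}

\subsection{The Poincar\'e series as an integral}\label{sec:integral}
For an $\fo$-lattice $\Lambda\subseteq\fg$ and $x\in\fg$ put
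\[
H(x)=\big|\Lambda:\{y\in\Lambda\mid\omega_x(y,\Lambda)\subseteq\fo\}\big|.
\]
In a suitable basis of $\Lambda$ we have $\omega_x=\sum_i c_i\,b_{2i-1}^*\wedge b_{2i}^*$. Hence
\begin{equation}\label{eq:H}
H(x)=\prod_i\max(1,|c_i|)^2=\|\exp\omega_x\|^2,
\end{equation}
where $|\pi|=q^{-1}$ and the norm is the maximum norm defined by $\Lambda$. In particular, changing $\Lambda$ changes $H$ by a factor bounded above and below.

Choose $\Lambda$ to be a potent and saturable Lie lattice such that $\exp\Lambda$ is open in $G$. By the Kirillov orbit method (\cite{Go}, see also \cite[Section~2]{AKOV}), the irreducible representations of $\exp\Lambda$ correspond to the co-adjoint orbits on the Pontryagin dual of $\Lambda$. The size of an orbit is the square of the degree of the representation, and it equals the index in $\Lambda$ of the radical of any of its members.

Fix an additive character $\psi$ of $\fk$ that is trivial on $\fo$ but not on $\pi^{-1}\fo$. The map $x\mapsto\psi(\langle x,\cdot\rangle)$ identifies the Pontryagin dual with $\fg/\Lambda^\perp$, where $\Lambda^\perp$ is the dual lattice, and the orbit of $x$ has size $H(x)$. Therefore
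\begin{equation}\label{eq:integral}
\zeta_{\exp\Lambda}(s)=\frac1{\vol(\Lambda^\perp)}\int_{\fg}H(x)^{-1-s/2}\,dx .
\end{equation}
So $\alpha(G)$ is the abscissa of convergence of this integral, and we may compute it with any lattice $\Lambda$.

\subsection{Proof of Theorem~\ref{main:div}}
The linear map $x\mapsto\omega_x$ is injective because $\fg$ is perfect. Hence $x\mapsto[\exp\omega_x]$ is a closed embedding of $\fg$ into the affine chart of $\mathbb{P}(\bigwedge\fg^*)$ where the coordinate of degree $0$ is non-zero. Translation by $z\in\fg$ extends to the projective space as exterior multiplication by $\exp\omega_z$. So the additive group $\fg$ acts on the closure of the image. Apply functorial resolution of singularities to this closure, followed by functorial principalization of the boundary. Neither step alters $\fg$, and actions of algebraic groups lift along both \cite[Theorems~3.35 and~3.36, Proposition~3.9.1]{Ko}. The result is an adapted compactification.

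Now let $X$ be any adapted compactification. Near a point of $X(\fk)$ choose coordinates $\tau_i$ in which the boundary is $\tau_1\cdots\tau_m=0$. Some coordinate $c$ of $\exp\omega_x$ has the property that all coordinates divided by $c$ are regular at the point. The function $1/c$ vanishes exactly on the boundary, so it is a unit times a monomial in $\tau_1,\dots,\tau_m$. The divisor of $dx$ is also supported on the boundary. By \eqref{eq:H}, the integrand of \eqref{eq:integral} is locally comparable to
\[
\prod_{i=1}^m|\tau_i|^{(1+s/2)f_{E_i}-A_{E_i}-1}\,d\tau ,
\]
where $E_i$ is the component $\tau_i=0$. This is integrable if $(1+s/2)f_E>A_E$ for all $E$. Since $X(\fk)$ is compact, the theorem follows.\qed

\section{Logarithmic derivations}\label{sec:log}

From here to the end of Part~\ref{part:two}, $\fg$ is simple over $\fk$, with root system $\Phi$ over $\kbar$ and Coxeter number $h$. We fix an adapted compactification $X$ and a boundary component $E$, and we extend scalars to $\kbar$.

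\subsection{The tangent lattice}
Let $x\in\fg\otimes\kbar(\fg)$ be the generic element of $\fg$. It is regular semisimple. Fix a Cartan subalgebra $\ft_0$ of $\fg$ and a finite extension $K$ of $\kbar(\fg)$ such that
\begin{equation}\label{eq:diag}
x\in\Ad(g)(\ft_0\otimes K)
\end{equation}
for some $K$-point $g$ of the adjoint group. Extend the valuation of $E$ to $K$, with ramification index $e$. Let $v$ be the normalized valuation of $K$, let $R$ be its valuation ring, and let $u$ be a uniformizer. Note that $\Q\subseteq R$. We put
\[
L=\fg\otimes R,\qquad A=eA_E,\qquad f=ef_E .
\]
The lattice $L$ is self-dual for the Killing form. As in \eqref{eq:H}, $f$ is the sum of the orders of the poles of the elementary divisors of $\omega_x$ on $L$.

\begin{defn}
A $\kbar$-derivation $\partial$ of $K$ is \emph{logarithmic} if $v(\partial\varphi)\geq v(\varphi)$ for all $\varphi\in K$. These derivations form an $R$-module $\cD$, and they act on $\fg\otimes K$ through the second factor. We put $T=\{\partial x\mid\partial\in\cD\}$.
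\end{defn}

\begin{lem}\label{lem:T}
The module $T$ is a lattice containing $L$, and $[T:L]=A$.
\end{lem}

\begin{proof}
Take coordinates $\tau_1,\tau_2,\dots$ at a general point of $E$, with $E$ given by $\tau_1=0$. The extension of residue fields is separable, so $du,d\tau_2,\dots$ is a basis of $\Omega_{R/\kbar}$. A derivation is logarithmic exactly when it preserves $R$ and $uR$. Thus $\cD$ is dual to the free module with basis $du/u,d\tau_2,\dots$. Since $\tau_1$ is a unit times $u^e$ and $e\in R^\times$, another basis of that module is $d\tau_1/\tau_1,d\tau_2,\dots$. The form $dx$ is a unit times $\tau_1^{-A_E}\,d\tau_1/\tau_1\wedge d\tau_2\wedge\cdots$, whence $[T:L]=eA_E$.

The connected group $\fg$ acts on $X$ and preserves $E$. So the constant vector fields on $\fg$ are regular on $X$ and tangent to $E$. They therefore lie in $\cD$, which gives $L\subseteq T$.
\end{proof}

\subsection{Invariants of the centralizer}
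Let $\ft$ be the centralizer of $x$ in $\fg\otimes K$. We view the roots as linear forms on $\ft$. For a function $m\colon\Phi\to\Z$ put
\[
\ft(m)=\{t\in\ft\mid v(\beta(t))\geq m_\beta\text{ for all }\beta\in\Phi\},\qquad \ft^+=\ft(0).
\]
Let $O=\ft\cap L$. The $\beta(t)$ are eigenvalues of $\ad t$, so $O\subseteq\ft^+$. Define
\begin{align*}
d_\beta&=-v(\beta(x)),& \Delta&=\sum_{\beta\in\Phi}d_\beta,& \delta&=[\ft^+:O],\\
k_\beta&=\min_{t\in O}v(\beta(t)),& \iota&=[\ft^+:\ft(k)].
\end{align*}
Then $O\subseteq\ft(k)\subseteq\ft^+$, so $0\leq\iota\leq\delta$.

\begin{lem}\label{lem:roots}
For every $m\colon\Phi\to\Z$ we have $[\ft^+:\ft(m)]\geq\frac1h\sum_{\beta\in\Phi}m_\beta$.
\end{lem}

\begin{proof}
Every subset $S\subseteq\Phi$ satisfies $|S|\leq h\dim\operatorname{Span}S$. Indeed $\Phi\cap\operatorname{Span}S$ is conjugate to a subsystem generated by simple roots. If a component of it has rank $r'$ and highest root of height $h'-1$, then it has $h'r'$ roots, and $h'\leq h$ (see \cite[Chapter~VI, \S1]{Bo}).

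As $|\Phi|=h\dim\ft$, adding a constant to $m$ changes both sides of the claim by the same amount. So assume $m\geq0$, and put $S_\ell=\{\beta\mid m_\beta\geq\ell\}$. Choose a basis $B\subseteq\Phi$ of $\ft^*$ such that $B\cap S_\ell$ spans $\operatorname{Span}S_\ell$ for all $\ell$. Since $\Q\subseteq R$, the roots in $B$ are coordinates on $\ft^+$. Hence
\[
[\ft^+:\ft(m)]\geq\sum_{\beta\in B}m_\beta=\sum_{\ell\geq1}\dim\operatorname{Span}S_\ell\geq\frac1h\sum_{\ell\geq1}|S_\ell|=\frac1h\sum_{\beta\in\Phi}m_\beta.\qedhere
\]
\end{proof}

For $g$ as in \eqref{eq:diag} and $\partial\in\cD$ put $\eta_\partial=(\partial g)g^{-1}\in\fg\otimes K$. For $t\in\ft$ the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\partial t=t^\partial+[\eta_\partial,t],\qquad\text{where } t^\partial\in\ft\text{ and }\beta(t^\partial)=\partial(\beta(t))\text{ for all }\beta\in\Phi.
\end{equation}

\begin{lem}\label{lem:kd}
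For all $\beta\in\Phi$ we have $0\leq k_\beta\leq d_\beta$.
\end{lem}

\begin{proof}
Let $t_\beta\in\ft$ correspond to $\beta$ under the Killing form. For $z\in L$ choose $\partial\in\cD$ with $\partial x=z$. Since $[\eta_\partial,x]$ is orthogonal to $\ft$, equation \eqref{eq:leibniz} gives
\[
\langle t_\beta,z\rangle=\partial(\beta(x))\in\beta(x)R.
\]
As $L$ is self-dual, $t_\beta/\beta(x)\in O$. The claim follows because $\beta(t_\beta)$ is a non-zero rational number.
\end{proof}

\subsection{Admissible lattices}

\begin{defn}
A lattice $Y\subseteq\fg\otimes K$ is \emph{admissible} if it contains $L+\ft^+$ and, for some choice of $g$ in \eqref{eq:diag}, all the $\eta_\partial$ with $\partial\in\cD$. Let $N$ be the least value of $[Y:L]$ for admissible $Y$.
\end{defn}

All our upper bounds come from the following inequalities, combined with estimates for $N$.

\begin{prop}\label{prop:basic}
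We have $f\geq\Delta+2\delta$ and $A\leq(1+1/h)\Delta+N$. Consequently, for all $c\geq0$,
\begin{equation}\label{eq:master}
A-(1+c)f\leq\Big(\frac1h-c\Big)\Delta+N-2(1+c)\delta .
\end{equation}
\end{prop}

\begin{proof}
Let $Y$ be admissible with respect to $g$, and put $L^+=\Ad(g)L$. This lattice is the direct sum of $\ft^+$ and of lattices in the root spaces of $\ft$. Since $\det\Ad(g)=1$, we have $[L^+:L]=0$.

The radical of $\omega_x$ is $\ft$, so the non-zero elementary divisors of $\omega_x$ on $L$ are those of the induced form on $L/O$. A basis of root vectors shows that the determinant of $\omega_x$ on $L^+/\ft^+$ has valuation $-\Delta$. Moreover
\[
[L/O:L^+/\ft^+]=[L:L^+]+[\ft^+:O]=\delta.
\]
So the determinant on $L/O$ has valuation $-\Delta-2\delta$, and $f\geq\Delta+2\delta$.

By \eqref{eq:leibniz} with $t=x$, we have $T\subseteq\ft(-d)\oplus[Y,x]$. The map $\ad x$ identifies $(\fg\otimes K)/\ft$ with the sum of the root spaces, and its determinant there has valuation $-\Delta$. Hence
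\[
A=[T:L^+]\leq[\ft(-d):\ft^+]+\Delta+[Y/(Y\cap\ft):L^+/\ft^+].
\]
The first term is at most $\Delta/h$ by Lemma~\ref{lem:roots}. The last equals $[Y:L]-[Y\cap\ft:\ft^+]$, which is at most $[Y:L]$.
\end{proof}

By Theorem~\ref{main:div}, to prove $\alpha(G)\leq2c$ it suffices to show that the right-hand side of \eqref{eq:master} is non-positive for every $E$.

The residue field of $R$ is infinite, so there is $a\in O$ with $v(\beta(a))=k_\beta$ for all $\beta\in\Phi$. We fix such an element.

\begin{lem}\label{lem:kernel}
Let $Z\subseteq\fg\otimes K$ be an $R$-submodule that is stable under $\ad a$. Assume that it contains $L+\ft^+$ and, for some choice of $g$, all the $\eta_\partial$. If the kernel of $\ad a$ on $Z/L$ has length at most $S<\infty$, then $N\leq\delta-\iota+S$.
\end{lem}

\begin{proof}
Put $Y=\{\eta\in Z\mid[\eta,a]\in L+\ft(k)\}$. This module contains $L$ and $\ft^+$. For $\partial\in\cD$ we have $\partial a\in L$ and $a^\partial\in\ft(k)$, so $\eta_\partial\in Y$ by \eqref{eq:leibniz}. The map $\ad a$ sends $Y/L$ to $(L+\ft(k))/L\cong\ft(k)/O$, which has length $\delta-\iota$, and its kernel has length at most $S$. So $Y$ is an admissible lattice with $[Y:L]\leq\delta-\iota+S$.
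\end{proof}

\subsection{Proof of Theorem~\ref{main:all}}
Choose positive roots and put $\Theta=\sum_{\beta>0}k_\beta$. We may multiply $g$ on the right by an element of the torus with Lie algebra $\ft_0$. By the Iwasawa decomposition we may therefore assume $g=g_0g_1$, where $g_0$ is an $R$-point of the adjoint group and $g_1$ lies in the positive unipotent subgroup. Let $\fn$ be the sum of the positive root spaces of $\ft$. Then $\ft^+\subseteq L+\fn$ and
\[
\eta_\partial=(\partial g_0)g_0^{-1}+\Ad(g_0)\big((\partial g_1)g_1^{-1}\big)\in L+\fn .
\]
The kernel of $\ad a$ on $(L+\fn)/L\cong\fn/(\fn\cap L)$ has length $v(\det(\ad a|_\fn))=\Theta$. Lemma~\ref{lem:kernel} gives
\begin{equation}\label{eq:springer}
N\leq\delta-\iota+\Theta .
\end{equation}
Lemmas~\ref{lem:roots} and~\ref{lem:kd} give $\delta\geq\iota\geq2\Theta/h$ and $0\leq\Theta\leq\Delta/2$. So \eqref{eq:master} yields
\[
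A-(1+c)f\leq\Big(\frac1h-c\Big)\Delta+\Big(1-\frac{4(1+c)}h\Big)\Theta .
\]
Take $c=\max\{1/h,\,(h-2)/(2h+4)\}$. If the coefficient of $\Theta$ is non-positive, then so is the right-hand side. Otherwise we replace $\Theta$ by $\Delta/2$ and obtain the bound
\[
\frac{h-2-c(2h+4)}{2h}\,\Delta\leq0 .
\]
Thus $\alpha(G)\leq2c$.

We also recall why the lower bound holds. The forms $\omega_x$ have rank at most $|\Phi|$, so $H$ is at most a constant times $q^{m|\Phi|}$ on $\pi^{-m}\Lambda$. This set has volume $q^{m\dim\fg}\vol(\Lambda)$, and $\dim\fg=(1+1/h)|\Phi|$. Hence \eqref{eq:integral} diverges for $0\leq s<2/h$.\qed

\part{Groups of type $A$}\label{part:two}

\section{Spectral projections}

We keep the notation of Section~\ref{sec:log}, with $\fg=\mathfrak{sl}_n$ over $\kbar$ and $h=n$. Put $M=R^n$. It is convenient to work in $\End(K^n)$. A lattice of endomorphisms that contains $1$ and has all traces in $R$ is the direct sum of $R\cdot1$ and its traceless part. We therefore add $R\cdot1$ to $L$, $O$, $\ft^+$, $\ft(k)$ and to admissible lattices, and we take $g\in\GL_n(K)$. This changes none of the numerical invariants. Now $L=\End(M)$.

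Write $x=\sum_i\lambda_ie_i$, where the $e_i$ are the spectral projections, of rank one. Then $\ft^+=\bigoplus_iRe_i$, and we write $t_i$ for the coefficient of $e_i$ in $t\in\ft^+$. Roots are indexed by pairs $i\neq j$, and $d_{ij}=-v(\lambda_i-\lambda_j)$. Let $w_i\geq0$ be the least integer with $u^{w_i}e_i\in L$, and put $W=\sum_iw_i$.

\subsection{Poles of the projections}

\begin{lem}\label{lem:gap}
For all $i\neq j$ we have $w_i\leq d_{ij}$. In particular $(n-1)W\leq\Delta$.
\end{lem}

\begin{proof}
Put $S_i=\sum_{l\neq i}e_l/(\lambda_i-\lambda_l)$. Given $z\in L$, Lemma~\ref{lem:T} provides $\partial\in\cD$ such that $\partial x$ is the traceless part of $z$. Differentiating $xe_i=e_ix=\lambda_ie_i$ and $e_i^2=e_i$ gives
\[
\partial(\lambda_i-\lambda_j)=\tr((e_i-e_j)z),\qquad\partial e_i=S_ize_i+e_izS_i;
\]
the scalar part of $z$ contributes to neither formula. Since $\partial$ is logarithmic and $z\in L$ is arbitrary, the first formula shows that
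\begin{equation}\label{eq:diff}
(e_i-e_j)/(\lambda_i-\lambda_j)\in L .
\end{equation}
The second shows that $S_ize_i+e_izS_i\in u^{-w_i}L$ for all $z\in L$. Letting $z$ run through the matrix units, we see that all entries of $S_i\otimes e_i+e_i\otimes S_i$ have valuation at least $-w_i$. In characteristic $0$ the symmetric product of two non-zero vectors is non-zero. Applied to the leading coefficients of $S_i$ and $e_i$, this forces $S_i\in L$.

Put $\sigma_i=\sum_{l\neq i}1/(\lambda_i-\lambda_l)$. By \eqref{eq:diff},
\[
\sigma_ie_i=S_i+\sum_{l\neq i}\frac{e_i-e_l}{\lambda_i-\lambda_l}\in L,
\]
so $v(\sigma_i)\geq w_i$ for all $i$.

Suppose now that $w_i>d_{ij}$, and let $C=\{m\mid v(\lambda_m-\lambda_i)\geq-d_{ij}\}$. This set contains $i$ and $j$. For $m\in C$ we have $e_m-e_i\in u^{-d_{ij}}L$ by \eqref{eq:diff}, so $w_m=w_i$. Hence $(\lambda_m-\lambda_i)\sigma_m\in uR$ for all $m\in C$. On the other hand, consider
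\[
\sum_{m\in C}(\lambda_m-\lambda_i)\sigma_m=\sum_{m\in C}\sum_{l\neq m}\frac{\lambda_m-\lambda_i}{\lambda_m-\lambda_l}.
\]
The terms with $l\notin C$ lie in $uR$. For $l,m\in C$, the terms indexed by $(m,l)$ and $(l,m)$ add up to $1$. So the sum is congruent modulo $u$ to $\binom{|C|}2$, which is a unit. This is a contradiction.
\end{proof}

\subsection{Two lattices around $M$}\label{sec:two}
Choose eigenvectors $\xi_i$ with $e_iM=R\xi_i$, and let $g$ be the matrix with columns $\xi_i$. Put
\[
M^+=\bigoplus_iR\xi_i,\qquad M^-=\bigoplus_iRu^{w_i}\xi_i .
\]
Then $M^+$ is the smallest $\ft^+$-stable lattice containing $M$, and $M^-$ is the largest one contained in $M$.

We choose a triangular basis of $M$ as follows. Call any one of the indices $1$, and take an element of $M$ whose $\xi_1$-coordinate is $1$. Among the elements of $M$ with $\xi_1$-coordinate $0$, find a coordinate of least valuation, call its index $2$, and continue in the same way. After this renumbering, $M$ has a basis $u^{y_j}\xi'_j$ with
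\begin{equation}\label{eq:basis}
\xi_j'\in\xi_j+\sum_{l>j}R\xi_l,\qquad 0=y_1\leq y_2\leq\dots\leq y_n .
\end{equation}
The freedom in the choice of the first index will matter for $n=7$.

By \eqref{eq:basis} we can write $g=g_1\operatorname{diag}(u^{-y_j})g_2$ with $g_1,g_2\in\GL_n(R)$. For $\partial\in\cD$ it follows that
\begin{equation}\label{eq:cartan}
\begin{split}
\eta_\partial&=(\partial g_1)g_1^{-1}-g_1\operatorname{diag}(y_j\,\partial u/u)g_1^{-1}+g\,(g_2^{-1}\partial g_2)\,g^{-1}\\
&\in\End(M)+\End(M^+).
\end{split}
\end{equation}
As the residue field is infinite, there is $\xi\in M$ all of whose coordinates in the basis $\xi_1,\dots,\xi_n$ are units. We fix such a vector.

\begin{lem}\label{lem:conductor}
We have $W\leq2\delta$.
\end{lem}

\begin{proof}
The map $t\mapsto t\xi$ is an isomorphism $\ft^+\to M^+$ that sends $O$ into $M$. So $\delta\geq[M^+:M]$. The same argument for the dual lattice of $M$ and the transposed action gives $\delta\geq[M:M^-]$. The sum of the two right-hand sides is $W$.
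\end{proof}

\begin{lem}\label{lem:birkhoff}
Put $Q=\lfloor n^2/4\rfloor$. Then $N\leq QW/n$.
\end{lem}

\begin{proof}
We have $\eta_\partial\xi_i=\partial\xi_i$ and $\xi_i\in u^{-w_i}M$. Since $\partial$ is logarithmic, $\eta_\partial M^-\subseteq M$. Every element of $\End(M)$ also maps $M^-$ into $M$. So by \eqref{eq:cartan} the lattice
\[
Y=\End(M)+Y',\qquad Y'=\{\eta\in\End(M^+)\mid\eta M^-\subseteq M\},
\]
contains all the $\eta_\partial$. It contains $\ft^+$ too, so it is admissible.

Put $P=M^+/M$. The surjection $\End(M^+)\to\Hom(M^+,P)$ has its kernel inside $\End(M)$. Under this map, $Y'$ is the preimage of $\Hom(M^+/M^-,P)$, and $Y'\cap\End(M)$ is the preimage of $\Hom(P,P)$. Let $n_\ell=\#\{i\mid w_i\geq\ell\}$ and $m_\ell=\#\{i\mid y_i\geq\ell\}$. These two modules of homomorphisms have lengths $\sum_{\ell\geq1}n_\ell m_\ell$ and $\sum_{\ell\geq1}m_\ell^2$. Therefore
\[
[Y:L]=\sum_{\ell\geq1}m_\ell(n_\ell-m_\ell)\leq\sum_{\ell\geq1}\lfloor n_\ell^2/4\rfloor\leq\frac Qn\sum_{\ell\geq1}n_\ell=\frac{QW}n ,
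\]
because $\lfloor m^2/4\rfloor/m$ increases with $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{main:typeA}(1)}
Let $n\geq5$ and $c=(Q-1)/n^2$. Then $c\geq1/n$ and $Q/n-1-c=(n-1)(c-1/n)$. By \eqref{eq:master} and Lemmas~\ref{lem:conductor} and~\ref{lem:birkhoff},
\[
A-(1+c)f\leq\Big(\frac1n-c\Big)\Delta+\Big(\frac Qn-1-c\Big)W=\Big(c-\frac1n\Big)\big((n-1)W-\Delta\big).
\]
This is non-positive by Lemma~\ref{lem:gap}. Hence $\alpha(G)\leq2c$.\qed

\section{The range $n\leq7$}

We shall prove that $N\leq\frac{16}7\delta$ for $n\leq7$. Number the indices as in \eqref{eq:basis}, and put
\[
\nu_1=0,\qquad\nu_j=\max_{i<j}k_{ij}\quad(j\geq2).
\]

\subsection{Triangular estimates}

\begin{lem}\label{lem:triangular}
For every $n$ we have
\[
\iota\geq\sum_j\nu_j,\qquad\delta\geq\sum_j\max(y_j,\nu_j),\qquad N\leq\delta-\iota+\sum_{i<j}\min(y_j-y_i,\,k_{ij}).
\]
\end{lem}

\begin{proof}
The colength of a sublattice of $\ft^+$ is the sum over $j$ of the least value of $v(t_j)$, taken over its elements $t$ with $t_1=\dots=t_{j-1}=0$. If such an element lies in $\ft(k)$, then $v(t_j)=v(t_j-t_i)\geq k_{ij}$ for all $i<j$, so $v(t_j)\geq\nu_j$. If it lies in $O$, then in addition $t\xi\in M$ has its first $j-1$ coordinates equal to $0$, so $v(t_j)\geq y_j$ by \eqref{eq:basis}. This proves the first two inequalities.

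For the third, \eqref{eq:cartan} allows us to apply Lemma~\ref{lem:kernel} to $Z=\End(M)+\End(M^+)$. Write matrices in the basis $\xi_1',\dots,\xi_n'$ of $M^+$. An integral matrix preserves $M$ if and only if its $(j,i)$-entry is divisible by $u^{y_j-y_i}$ for all $i<j$. Thus $Z/L$ is a quotient of the module of strictly lower triangular integral matrices, namely
\[
Z/L\cong\bigoplus_{i<j}R/u^{y_j-y_i}R .
\]
The matrix of $a$ is lower triangular with diagonal entries $a_1,\dots,a_n$. So $\ad a$ preserves the filtration of $Z/L$ by distance from the diagonal. On the associated graded module it multiplies the $(j,i)$-entry by $a_j-a_i$, which has valuation $k_{ij}$. Its kernel on $Z/L$ therefore has length at most $\sum_{i<j}\min(y_j-y_i,k_{ij})$.
\end{proof}

\subsection{An inequality on seven points}
The numbers $k_{ij}=v(a_i-a_j)$ are non-negative integers and satisfy
\begin{equation}\label{eq:ultra}
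k_{ij}=k_{ji},\qquad k_{ij}\geq\min(k_{il},k_{lj})\quad\text{for distinct }i,j,l.
\end{equation}
For each $\ell\geq1$ the relation ``$i=j$ or $k_{ij}\geq\ell$'' is therefore an equivalence relation. We call its classes the \emph{$\ell$-classes}.

\begin{lem}\label{lem:seven}
Let $0=y_1\leq\dots\leq y_7$. Let $k_{ij}$, for distinct $i,j\in\{1,\dots,7\}$, be non-negative integers satisfying \eqref{eq:ultra}, and define $\nu_j$ as above. Assume that for every $\ell\geq1$ the $\ell$-class of $1$ either has at most four elements or is all of $\{1,\dots,7\}$. Then
\[
\sum_{i<j}\min(y_j-y_i,\,k_{ij})\leq\sum_j\nu_j+\frac97\sum_j\max(y_j,\nu_j).
\]
\end{lem}

\begin{proof}
For $i<j$ put $c_{ij}=1$ if $j-i\geq3$, put $c_{57}=5/7$, and put $c_{ij}=0$ otherwise. Let
\[
(b_2,\dots,b_7)=\tfrac17(16,16,16,12,8,7).
\]
We bound each minimum by $(1-c_{ij})(y_j-y_i)+c_{ij}k_{ij}$. Since $y_1=0\leq y_2$ and $y_5\leq y_6$,
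\begin{equation}\label{eq:ypart}
\begin{split}
\sum_{i<j}(1-c_{ij})(y_j-y_i)&=\tfrac97y_7+y_6+\tfrac57y_5-y_2\\
&\leq\tfrac97y_7+\tfrac87y_6+\tfrac47y_5=\sum_{j\geq2}\big(\tfrac{16}7-b_j\big)y_j .
\end{split}
\end{equation}
We claim that
\begin{equation}\label{eq:kpart}
\sum_{i<j}c_{ij}k_{ij}\leq\sum_{j\geq2}b_j\nu_j .
\end{equation}
We have $\nu_j\geq\ell$ exactly when $j$ is not the least element of its $\ell$-class. Summing over $\ell\geq1$, it therefore suffices to show that every $\ell$-class $C$, with least element $i_0$, satisfies
\[
\sum_{i,j\in C,\ i<j}c_{ij}\leq\sum_{j\in C\smallsetminus\{i_0\}}b_j .
\]
If $C=\{1,\dots,7\}$, both sides equal $75/7$. Otherwise charge $c_{i_0j}$ to $j$, and for $i_0<i<j$ charge $c_{ij}$ to $i$. If the index $2$ lies in $C\smallsetminus\{i_0\}$, then $1\in C$ and $|C|\leq4$. In that case $C$ contains at most two of $5,6,7$, and the index $2$ receives a charge of at most $2$. The indices $3,4,5,6,7$ receive at most $2,\,2,\,12/7,\,1,\,1$ respectively. So each $j$ receives at most $b_j$, which proves \eqref{eq:kpart}.

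Finally add \eqref{eq:ypart} and \eqref{eq:kpart}. As $1\leq b_j\leq16/7$, we have
\[
b_j\nu_j+\big(\tfrac{16}7-b_j\big)y_j\leq\nu_j+\tfrac97\max(y_j,\nu_j).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main:typeA}(2)}
First let $n=7$, and let $k_0$ be the least of the $k_{ij}$. There are at least two $(k_0+1)$-classes, so one of them has at most three elements. In Section~\ref{sec:two} choose the first index in this class. The $\ell$-class of $1$ is then everything for $\ell\leq k_0$, and it has at most three elements for $\ell>k_0$. So Lemma~\ref{lem:seven} applies.

If $n<7$, insert $7-n$ new indices before the given ones. Give each of them the value $y=0$, and put $k=0$ for every pair that involves a new index. The hypotheses of Lemma~\ref{lem:seven} then hold, and neither side of its conclusion changes.

In both cases Lemmas~\ref{lem:triangular} and~\ref{lem:seven} give
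\[
N\leq\delta-\iota+\sum_j\nu_j+\frac97\sum_j\max(y_j,\nu_j)\leq\frac{16}7\,\delta\leq2\Big(1+\frac1n\Big)\delta .
\]
So the right-hand side of \eqref{eq:master} is non-positive for $c=1/n$, and $\alpha(G)\leq2/n$. The reverse inequality is part of Theorem~\ref{main:all}.\qed

\part{Lower bounds}\label{part:three}

\section{Proof of Theorem~\ref{main:lower}}

We return to the field $\fk$. We may take $\bG$ to be an adjoint Chevalley group, of rank $r$ say, with split maximal torus $\mathbf T$ and positive unipotent subgroup $\mathbf U$. Let $G=\bG(\fo)$, and compute $H$ with the Chevalley lattice $\Lambda\subseteq\fg$. Put $b=\sum_{\beta\in\Phi^+}\beta(\lambda)$. For $m\geq1$ put $D=m\theta(\lambda)$, and let $\mathcal C_m$ be the set of cosets $gG$ contained in $G\lambda(\pi^m)G$. Then
\[
|\mathcal C_m|\geq\big|\mathbf U(\fo):\lambda(\pi^m)\mathbf U(\fo)\lambda(\pi^{-m})\big|=q^{mb}.
\]

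\subsection{Small orbits}
For $gG\in\mathcal C_m$ the lattice $\Lambda'=\pi^D\Ad(g)\Lambda$ is contained in $\Lambda$, with index $q^{D\dim\fg}$. Let $x\in\pi^{-2D}\Ad(g)\Lambda$. The Killing form is integral on $\Lambda$, so $\omega_x(\Lambda',\Lambda')\subseteq\fo$. Now $\psi\circ\omega_x$ induces a non-degenerate alternating pairing on a quotient of $\Lambda$ of order $H(x)$. The image of $\Lambda'$ is isotropic, so its index is at least $H(x)^{1/2}$. Hence
\begin{equation}\label{eq:small}
H(x)\leq q^{2D\dim\fg}\qquad\text{for all }x\in\pi^{-2D}\Ad(g)\Lambda .
\end{equation}

\subsection{Overlaps}
Fix a non-empty compact open set $\Gamma$ of regular elements of $\operatorname{Lie}(\mathbf T)\cap\Lambda$, and put $\Omega=\Ad(G)\Gamma$. This is an open subset of $\Lambda$. We claim that any point of $\fg$ lies in $\Ad(g)\Omega$ for at most $C_1m^r$ cosets $gG\in\mathcal C_m$, where $C_1$ is independent of $m$ and of the point.

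Suppose that the point lies in one of these sets. Choosing the representative $g$ suitably, we may write it as $\Ad(g)\gamma$ with $\gamma\in\Gamma$. Let it also lie in $\Ad(g')\Omega$, with $g'G\in\mathcal C_m$. By the Iwasawa decomposition, $g^{-1}g'\in tzG$ for some $t\in\mathbf T(\fk)$ and $z\in\mathbf U(\fk)$. Then $\Ad(z^{-1})\gamma\in\Lambda$.

The map $(z,\gamma)\mapsto\Ad(z^{-1})\gamma$ is an isomorphism of varieties
\[
\mathbf U\times\operatorname{Lie}(\mathbf T)^{\mathrm{reg}}\longrightarrow\operatorname{Lie}(\mathbf T)^{\mathrm{reg}}+\operatorname{Lie}(\mathbf U).
\]
The preimage of the compact set $\Gamma+(\operatorname{Lie}(\mathbf U)\cap\Lambda)$ is compact, so $z$ lies in a compact set independent of $m$. Since $g,g'\in G\lambda(\pi^m)G$, the values of the roots on $t$ then have valuations bounded by a constant times $m$. This leaves at most a constant times $m^r$ possibilities for $t\,\mathbf T(\fo)$, and for each of them a bounded number of possibilities for $tzG$. The claim follows.

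\subsection{Divergence}
Each set $\pi^{-2D}\Ad(g)\Omega$ has volume $q^{2D\dim\fg}\vol(\Omega)$. By the claim, their union over $gG\in\mathcal C_m$ has volume at least $C_2m^{-r}q^{mb+2D\dim\fg}$, with $C_2>0$ independent of $m$. For $s\geq0$, inequality \eqref{eq:small} now gives
\[
\int_\fg H(x)^{-1-s/2}\,dx\geq C_2\,m^{-r}\,q^{m(b-s\,\theta(\lambda)\dim\fg)} .
\]
If $s<b/(\theta(\lambda)\dim\fg)$, the right-hand side is unbounded as $m\to\infty$. By \eqref{eq:integral}, this proves Theorem~\ref{main:lower}.\qed

\begin{thebibliography}{99}

\bibitem{AA} A. Aizenbud and N. Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. \textbf{204} (2016).

\bibitem{AKOV} N. Avni, B. Klopsch, U. Onn and C. Voll, \emph{Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups}, Duke Math. J. \textbf{162} (2013).

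\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee and N. Srivastava, \emph{Gaussian regularization of the pseudospectrum and Davies' conjecture}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem{Bi} G. Birkhoff, \emph{Subgroups of abelian groups}, Proc. London Math. Soc. (2) \textbf{38} (1935).

\bibitem{Bo} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 4--6}, Springer, 2002.

\bibitem{Bu} N. Budur, \emph{Rational singularities, quiver moment maps, and representations of surface groups}, arXiv:1809.05180.

\bibitem{CT} A. Chambert-Loir and Y. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. \textbf{148} (2002).

\bibitem{Go} J. Gonz\'alez-S\'anchez, \emph{Kirillov's orbit method for $p$-groups and pro-$p$ groups}, Comm. Algebra \textbf{37} (2009).

\bibitem{HSS} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, arXiv:2108.07306.

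\bibitem{Ja} A. Jaikin-Zapirain, \emph{Zeta function of representations of compact $p$-adic analytic groups}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. \textbf{62} (1988).

\bibitem{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. 166, Princeton University Press, 2007.

\bibitem{LL} M. Larsen and A. Lubotzky, \emph{Representation growth of linear groups}, J. Eur. Math. Soc. \textbf{10} (2008).

\bibitem{Zo} M. Zordan, \emph{Poincar\'e series of Lie lattices and representation zeta functions of arithmetic groups}, arXiv:1704.04165.

\end{thebibliography}

\end{document}
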